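# Unique symplectic fillings, non-smoothable surface singularities, and canonical curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the symplectic fillings of singularity links whose exceptional curves are sufficiently negative, without assuming that the link is planar or Seifert fibered. Our tool is a structure theorem: every minimal filling comes from the resolution by surgery along a part of the exceptional curve, and the topology of the filling bounds the canonical degree of that part.

It follows that the link of any rational singularity with self-intersections at most $-5$ has a unique minimal filling. With self-intersections at most $-4$, every minimal filling is diffeomorphic to a Milnor fiber. Under a condition on valencies, uniqueness extends to trees of curves of any genus $g$, with the bound $-5(g+1)$. For arbitrary graphs, a non-rational singularity with sufficiently negative exceptional curves has no smoothing.

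## 1. Introduction

The aim of this paper is to determine all symplectic fillings for a large class of singularity links, and to use fillings to obstruct smoothings. We work with pseudoholomorphic curves in closed 4-manifolds, and need neither open books nor ruled compactifications.

Let $(X,0)$ be a normal complex surface singularity. Its link $Y$ has a canonical contact structure $\xi$, which depends only on the resolution graph [CNP]. The minimal resolution is a symplectic filling of $(Y,\xi)$, and so is the Milnor fiber of any smoothing. Plamenevskaya and Starkston [PS1] showed that there can be other, *unexpected*, fillings, even for rational singularities. It is a basic problem to decide which links have none [BNP, Question 1.3].

Throughout, we assume that the minimal resolution is *good*: its exceptional curve $E=\bigcup E_v$ has smooth components and normal crossings. This holds for all rational singularities. We write $g_v$ for the genus of $E_v$, $-b_v$ for its self-intersection, $a(v)$ for the valency of $v$, and
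$$k_v=K\cdot E_v=b_v+2g_v-2\ge 0 .$$

Kollár conjectured that a rational singularity with all $b_v\ge5$ has only the Artin smoothing component [Ko]. De Jong and van Straten proved this when the fundamental cycle is reduced [dJvS]. Under the same hypothesis, the link has a unique minimal filling [PS1, Theorem 1.2]. See [Pl] for a second proof, and [BS] for earlier work on graphs with three legs. The proofs in [PS1, Pl] use a planar open book, which exists only for reduced fundamental cycle [GGP]. In positive genus, uniqueness is known for a single sufficiently negative curve [OO], where the filling embeds in a ruled surface. Our first theorem covers all rational singularities, as well as trees with any number of curves of positive genus.

**Theorem 1.1.** *Suppose that $(X,0)$ is rational, or that its resolution graph is a tree with $b_v>a(v)+2g_v$ for all $v$. If*
$$b_v\ge 5(g_v+1)\quad\text{for all } v,$$
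*then the resolution is the only strong symplectic filling of $(Y,\xi)$, up to blow-up and symplectic deformation.*

The bound is optimal in genus $0$ and $1$. The complements of a conic and of a cubic in $\mathbb{CP}^2$ are second fillings for single curves with $(g,b)=(0,4)$ and $(1,9)$. For $g\ge2$, the complement of a curve of bidegree $(2,g+1)$ in $\mathbb{CP}^1\times\mathbb{CP}^1$ shows that $4(g+1)$ is not enough. The graph has to be a tree, since every cusp link has infinitely many strong fillings [KO].

It was left open in [PS1] whether unexpected fillings appear once $(-4)$ spheres are allowed. They do not, if no curve is less negative.

**Theorem 1.2.** *Let $(X,0)$ be rational, with $b_v\ge4$ for all $v$. Then every minimal symplectic filling of $(Y,\xi)$ is deformation equivalent to the rational blowdown of the resolution along a set of disjoint $(-4)$ curves. In particular, it is diffeomorphic to a Milnor fiber of $(X,0)$.*

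The classical obstructions to smoothing a normal surface singularity mostly concern cones [Pi, Te] and Gorenstein singularities [W2, LW]. We obtain one that applies to every graph, cycles included, and to every analytic structure.

**Theorem 1.3.** *Suppose that $b_v\ge 5(g_v+1)+9a(v)$ for all $v$. Then $(X,0)$ is smoothable only if it is rational.*

All three results come from one structure theorem. Let $U$ be a convex neighborhood of $E$. For a filling $W$ of $Y$, set
$$\delta(W)=(2\chi+3\sigma)(W)-(2\chi+3\sigma)(U).$$
If $E'$ is a union of components of $E$, a *surgery along $E'$* replaces a convex neighborhood of $E'$ in $U$ by a filling of its boundary. Rational blowdown is an example.

**Theorem 1.4.** *Every minimal strong filling $W$ of $(Y,\xi)$ is deformation equivalent to a surgery along a curve $E'\subset E$, possibly empty, with $K\cdot E'\le 2\delta(W)$.*

Theorem 5.1 gives a sharper form. For the proof, we put the singularity on a projective surface with a canonical divisor $C$ and replace $U$ by $W$. Taubes' theorem gives a pseudoholomorphic canonical curve in the resulting closed manifold. We force it to follow $C$ outside $W$, using the localization by a holomorphic 2-form due to Lee and Parker [Le, LP]. Its Euler characteristic inside $W$ is then controlled by $\delta(W)$.

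If that Euler characteristic is positive, some component is a disk, and removing the disk deletes a vertex of the graph. To treat curves of positive genus, we also drag the canonical curve many times around a loop in $E_v$, which forces it to acquire genus. Earlier uses of Taubes' theorem to constrain fillings include [Sp, LMY]. The deletion of a vertex resembles the splittings of [CM], which require a virtually overtwisted torus neighborhood and so do not apply to $\xi$.

### Organization of the paper

Section 2 sets up the projective model and the surgeries. In Section 3 we construct the canonical curve in a filling. Section 4 shows that a disk in this curve yields a surgery. The theorems are proved in Section 5, and Section 6 contains some questions.

## 2. Resolutions, potentials, and surgery

### 2.1. Fillings

A *filling* of a closed contact 3-manifold $(Y,\xi)$, possibly disconnected, is a compact symplectic manifold $(W,\omega)$ without closed components such that $\partial W=Y$, $\omega|_\xi>0$, and $\omega|_Y$ is exact. Such a form can be deformed near the boundary to a strong filling, also in families [E3]. For a rational homology sphere, every weak filling is a filling in this sense.

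Two fillings are *equivalent*, written $\simeq$, if a diffeomorphism that is the identity on $Y$ identifies their forms up to a path of fillings. A filling is *minimal* if it contains no symplectic $(-1)$ sphere. Equivalence preserves minimality.

### 2.2. A projective model

Since $\xi$ depends only on the graph, we may choose the analytic type. Take Riemann surfaces of genera $g_v$, and use coordinates $(z,w)$ on their cotangent bundles in which the tautological form is $w\,dz$. Plumb these bundles according to the graph by $(z',w')=(w,-z)$. The forms $dw\wedge dz$ agree, and the zero sections have squares $2g_v-2$. Blow up $k_v$ points on the $v$-th zero section, away from the nodes.

We obtain a curve $E$ with the given graph, and a holomorphic 2-form $\Omega_0$ near $E$ whose divisor is a disjoint union of *curvettes*. A curvette is a holomorphic disk meeting $E$ transversally at one smooth point. Any union of components of $E$ inherits this property. We therefore allow $E$ to be disconnected, and everything proved for $E$ applies to such unions.

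A *potential* for $E$ is a strictly plurisubharmonic function on a punctured neighborhood of $E$ of the form
$$\psi=\sum \nu_v\log|s_v|^2+(\text{smooth}),\qquad \nu_v>0,$$
where $s_v$ is the section of $\mathcal O(E_v)$ defining $E_v$. Radial vector fields normal to the components increase $\psi$, so $\psi$ has no critical points near $E$. Potentials form a convex set. Their low sublevel sets are thus a connected family of strictly pseudoconvex neighborhoods $U$ of $E$, with contact boundary $(Y,\xi)$; compare [CNP].

The intersection form of $U$ is nondegenerate. Hence $H^2(U;\mathbb R)\to H^2(Y;\mathbb R)$ vanishes, $b_1(Y)=b_1(E)$, and the boundary of a curvette is torsion in $H_1(Y)$.

**Lemma 2.1.** *A small neighborhood $U$ embeds in a smooth projective surface $S$, with one component for each connected component of $E$, such that:*

1. *$S$ has a holomorphic 2-form $\Omega$ whose divisor $C$ is smooth, is connected in each component of $S$, and meets $U$ in disjoint curvettes, $k_v$ of them on $E_v$;*
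2. *the map $H^1(S;\mathbb R)\to H^1(U;\mathbb R)$ is zero;*
3. *each component of $S$ has a class $H\in H^2(S;\mathbb R)$ that vanishes on $U$ and has $H\cdot C>0$;*
4. *$S$ has a Kähler form $\kappa$ that equals $dd^c\psi$ on $U\setminus E$ for a potential $\psi$.*

*Proof.* We may assume that $E$ is connected, and we contract it. By Parameswaran–van Straten [PvS], every normal surface singularity has an algebraic model whose local ring has divisor class group generated by the canonical class. Compactify such a model to a projective surface $S_0$, smooth away from $0$. Let $p:S_1\to S_0$ be the minimal resolution, and let $H_0$ be very ample on $S_0$.

The group $\operatorname{Pic}^0(S_1)$ is divisible, so it maps trivially to the cyclic class group. Each of its elements is thus of the form $\mathcal O(\sum m_vE_v)$ near $E$, and all $m_v=0$ because its degrees on the $E_v$ vanish. So $\operatorname{Pic}^0(S_1)\to\operatorname{Pic}^0(E)$ is trivial. By Hodge theory, $H^1(S_1;\mathbb R)\to H^1(E;\mathbb R)$ is zero.

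For large $m$, some section of $p_*\omega_{S_1}\otimes H_0^m$ agrees with $\Omega_0$ modulo $\mathfrak m_0^2\,p_*\omega_{S_1}$. Moreover, the sections of $\mathfrak m_0^2\,p_*\omega_{S_1}\otimes H_0^m$ embed $S_0\setminus0$. Bertini's theorem gives a smooth connected curve in $|K+mH_0|$ that meets $U$ in curvettes.

Let $S$ be the double cover of $S_1$ branched along a general member of $|2mH_0|$, and choose one of the two lifts of $U$. The preimage $C$ of our curve is a smooth connected canonical divisor, which gives (1). Since $H_0$ is nef and big, $H^1(S_1,H_0^{-m})=0$. So the cover does not change $H^1$, and (2) follows. For (3), pull back $H_0$. For (4), take the curvature of a positive metric on the pullback of an ample bundle $m'H_0-\sum\nu_vE_v$. ∎

We will need $\kappa$ to be a product in certain places. Let $P_v\subset E_v$ be the complement of an open disk containing all the nodes on $E_v$. Being contained in a Stein curve, $P_v$ has a holomorphic tubular neighborhood $P_v\times\{|w|<1\}$.

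Using a cutoff, replace the smooth part of $\psi$ near $P_v$ by the pullback of its restriction to $w=0$. Then add a large multiple of $|s_E|^2$, where $s_E$ defines $E$ and the metric is chosen so that $|s_E|=|w|$ near $P_v$. The result $\psi_1$ still has $dd^c\psi_1$ Kähler near $E$. A regularized maximum of $\psi$ and $\frac12\psi_1-\text{const}$ agrees with $\psi$ near $\partial U$. So we may assume that *near $P_v$, the form $\kappa$ is the sum of an area form on $P_v$ and a multiple of $i\,dw\wedge d\bar w$.*

### 2.3. Gluing

A *Kähler cobordism* is a compact complex surface $B$ with boundary $Z\sqcup Y$, where $Y$ is strictly pseudoconvex or empty, that admits a Kähler form $\beta$ with two properties. It is exact on $Y$. Near $Z$ it equals $dd^cG$, where $Z=\{G=0\}$ is a regular level and $G$ increases into $B$.

Let $V$ be a filling of $Z$. We make it strong, scale it down, and insert a piece of symplectization to form a symplectic manifold $V\cup B$. This works in families, so the result depends, up to equivalence, only on the equivalence class of $V$.

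**Lemma 2.2.** *Let $(W,\omega)$ be a filling of $Y$ with a tame almost complex structure $J$. Suppose that $B$, extended by a collar beyond $Z$, embeds $J$-holomorphically in $W$ by a map that is the identity on $Y$, and that $\omega|_Z$ is exact. Then $V=\overline{W\setminus B}$ is a filling of $Z$, and $W\simeq V\cup B$.*

*Proof.* The first claim holds because $\omega$ tames $J$. Choose a convex function $h$ with $h(t)=0$ for $t\le-\epsilon$ and $h'(t)=1$ for $t\ge-\epsilon/2$. Let $\beta_1$ be $\beta$ on $B$, $dd^ch(G)$ on the collar, and zero elsewhere. Cut off a primitive of $\omega$ in $\{-\epsilon/3\le G\le0\}$ to get a closed form $\omega'$ that vanishes on $B$. For large $s$, all forms on the segments from $\omega$ to $\omega+s\beta_1$ and from there to $\omega'+s\beta_1$ tame $J$. The last of them is, up to scale, a glued form on $V\cup B$. ∎

In particular, gluing does not depend on $\beta$ and is associative.

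Now let $E'\subset E$ be a union of components, with a small neighborhood $U'$ as above. Choose a curvette $D_v$ on each $E_v\not\subset E'$. For suitable positive integers $\nu'_v$ and $q$, the divisor $-\sum_{E_v\subset E'}\nu_v'E_v+q\sum D_v$ has positive degree on every component of $E$. It therefore has a metric of positive curvature near $E$. So there is a function
$$\psi'=\sum_{E_v\subset E'}\nu'_v\log|s_v|^2-q\sum\log|s_{D_v}|^2+(\text{smooth})\tag{2.1}$$
such that $dd^c\psi'$ extends to a Kähler form on $U$. Near $E'$ it is a potential, so $U\setminus U'$ is a Kähler cobordism.

We say that $W$ is a *surgery along $E'$* if $W\simeq W'\cup(U\setminus U')$ for a filling $W'$ of $\partial U'$. Then $\delta(W')=\delta(W)$, by additivity of $\chi$ and $\sigma$. If $W$ is minimal, so is $W'$. If $W'$ is in turn a surgery along $E''\subset E'$, then so is $W$.

## 3. Every minimal filling contains a canonical curve

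For a loop $\gamma\subset E_v$ avoiding the nodes, let $T_\gamma\subset Y$ be the torus of normal circles over $\gamma$. We call $v$ *essential* for a filling $W$ if $[T_\gamma]\ne0$ in $H_2(W;\mathbb R)$ for some nonseparating simple loop $\gamma$ in $E_v$. An essential vertex has $g_v\ge1$.

For each essential $v$, fix such a loop $\gamma_v$. After an isotopy, it passes through all the points of $C\cap E_v$. Choose $P_v$ containing $\gamma_v$ in its interior, and make $\kappa$ a product near $P_v$. Write $U_t=\{\psi\le t\}$ and $n=\sum k_v$.

**Proposition 3.1.** *Let $W$ be a connected minimal filling of $Y$. For every sufficiently negative $t_0$, it is equivalent to a filling $W^+$ of $\partial U_{t_0}$ containing a properly embedded oriented surface $F$ without closed components. The pair $(W^+,F)$ agrees with $(U_{t_0},C)$, with the form $\kappa$, near the boundary, and:*

1. *$\chi(F)\ge n-2\delta(W)$.*
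2. *If a component of $F$ has boundary on curvettes of distinct essential vertices $v_1,\dots,v_j$, then its genus is at least $g_{v_1}+\dots+g_{v_j}$.*
3. *If a component $\Delta$ of $F$ is a disk, then it is symplectic. If $D$ is the curvette with the same boundary, the identification of the normal bundles of $\Delta$ and $D$ near the boundary extends over the disk.*

We use two results of Taubes. A *$J$-cycle* is a sum of irreducible $J$-holomorphic curves with positive integer multiplicities.

* On a closed connected symplectic 4-manifold with $b_2^+>1$, the canonical class is represented by a $J$-cycle for every tame $J$. Its Gromov invariant is $\pm1$ by [T1], and this invariant is a combination of Gromov–Witten invariants [IP], which are defined for all tame $J$.
* If $J_k\to J$ smoothly, then $J_k$-cycles of locally bounded area have a subsequence that converges to a $J$-cycle on compact sets, both as currents and as sets [T2, §3].

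### 3.1. Localization

Choose $t_0$ so that $C\cap U_{t_0+2}$ consists of $n$ disks transverse to the levels of $\psi$. We also require that, over each $P_v$, the set $U_{t_0+2}$ lies in the product neighborhood. For large $\ell$, form the closed manifold
$$M_\ell=W\cup(S\setminus U_{-\ell}),$$
with symplectic form $\omega_\ell$ and canonical class $K$. Let $W^+$ be the complement of $S\setminus U_{t_0}$ in $M_\ell$. Then $W^+\simeq W$. Since $U$ is negative definite, $b_2^+(M_\ell)\ge b_2^+(S)\ge3$.

There is a constant $A$ with $K\cdot[\omega_\ell]\le A$ for all $\ell$. Indeed, cutting off the primitive of $\omega_\ell$ on the neck writes $[\omega_\ell]$ as a sum of two classes. One is a fixed class supported in $S\setminus U_{t_0-1}$. The other is a fixed class supported in $W$, multiplied by the factor by which $W$ was scaled down.

Let $I$ be the complex structure of $S$, let $\alpha=\operatorname{Re}\Omega$, and let $f\ge0$ be a smooth function with zero set $U_{t_0+1}$. For the Kähler metric, $\kappa$ and $\alpha$ are orthogonal self-dual forms. Following [Le], let $J_0$ be the orthogonal almost complex structure whose fundamental form is a positive multiple of $\kappa+f\alpha$. On a $J_0$-complex line of unit area, the two forms take the values
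$$\kappa=\frac{\sqrt2}{|\kappa+f\alpha|}>0,\qquad \alpha=\frac{f|\alpha|^2}{\sqrt2\,|\kappa+f\alpha|}\ge0.\tag{3.1}$$
So $\kappa$ tames $J_0$. Also, $J_0=I$ on $U_{t_0+1}\cup C$.

**Lemma 3.2.** *Let $\ell_k\ge k$, and let $J_k$ be almost complex structures on $M_{\ell_k}$ that equal $I$ on $U_{t_0+1}\setminus U_{-k}$ and converge smoothly to $J_0$ on $S\setminus U_{t_0+1}$. Let $\Sigma_k$ be $J_k$-cycles in the class $K$ whose areas in $S\setminus U_{-k}$ are bounded. Then $\Sigma_k$ converges to $C$, with multiplicity one, on compact subsets of $S\setminus E$.*

*Proof.* Any subsequence has a further subsequence converging to a $J_0$-cycle of finite area in $S\setminus E$. Near $E$ this cycle is complex analytic. By Bishop's extension theorem [Bi], its closure is a closed $J_0$-cycle $\Sigma_\infty$ in $S$ with no component in $E$.

Let $\theta$ be a closed 2-form on $S$ that is exact on $U$. It is cohomologous to a form $\tilde\theta$ vanishing near $E$, which extends by zero to $M_{\ell_k}$. The canonical classes of $M_{\ell_k}$ and $S$ agree near the support of $\tilde\theta$. Hence
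$$\int_{\Sigma_\infty}\theta=\int_{\Sigma_\infty}\tilde\theta=\lim\int_{\Sigma_k}\tilde\theta=\int_C\theta.$$
The form $\alpha$ vanishes on $E$, so it is exact on $U$. It also vanishes on $C$, so $\int_{\Sigma_\infty}\alpha=0$.

By (3.1), $\Sigma_\infty\subset U_{t_0+1}\cup C$. All compact curves in $U$ lie in $E$, so the components of $\Sigma_\infty$ are components of $C$. Taking $\theta$ to represent the classes $H$ of Lemma 2.1 shows that each occurs with multiplicity one. ∎

Thus, for a given area bound and large $k$, any such cycle $\Sigma$ has three properties:

* Its components that leave $W^+$ have multiplicity one.
* Outside $W^+$, it lies in a thin tubular neighborhood of $C$.
* On a prescribed compact subset of the interior of $U_{t_0+1}\setminus E$, it is a graph $C^1$-close to $C$. This is because it is a holomorphic branched cover of $C$ of degree one there.

Nothing is assumed here about the almost complex structure below the level $-k$.

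### 3.2. Twisting the neck

The following construction is made for all essential vertices at once. Choose an annulus $(\mathbb R/\mathbb Z)\times[-2,2]\subset P_v$ with coordinates $(x,y)$ and core $\gamma_v$. In its part $|y|<1$, fix disjoint disks $B_i$ centered at the points of $C\cap E_v$.

Call a subset of $P_v$ *small* if it is covered by finitely many disks of total diameter less than $d_0$. We take $d_0$ tiny compared with the $B_i$ and with the geometry of $P_v$. The remaining choices are made in the following order.

*The upper end.* Choose $r_0$ so that the circles $C\cap\{|w|=r_0\}$ lie in the interior of $U_{t_0}$ and project to a small set. Choose $k$ so that the three properties above hold for the area bound $2A+2$, on a compact set reaching from these circles past $\partial U_{t_0}$. We take the graph close enough to $C$ that its circles at $|w|=r_0$ also project to a small set.

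*The lower end.* Choose $r_2<r_1<r_0/2$ with $P_v\times\{|w|\le2r_1\}\subset U_{-k}$. There is $r_3\ll r_2$ with the following property. For every analytic curve of area at most $2A+2$ in a neighborhood of $P_v\times\{r_3\le|w|\le r_2\}$, there is a radius $r\in(r_3,r_2/2)$ such that its part over $|w|=r$ projects to a small set. Here the neighborhood is taken over a fixed open set containing $P_v$.

If no such $r_3$ existed, we could let $r_3\to0$ and take a limit of counterexamples. By Bishop's theorem the limit extends across $w=0$, where it meets $P_v$ in finitely many points. This contradicts the choice of the counterexamples.

*The closed manifold.* Take $\ell$ so large that $S\setminus U_{-\ell}$ contains $P_v\times\{r_3\le|w|\le r_0\}$ in its interior. Set $(M,\omega)=(M_\ell,\omega_\ell)$, and extend $J_0$ from $S\setminus U_{-\ell}$ to a tame structure $J$ on $M$.

*A perturbation of $\omega$.* We use real coefficients. By Mayer–Vietoris for $S$, the kernel of $H_2(Y)\to H_2(S\setminus U)$ is the image of $H_3(S)$. This image is zero by Lemma 2.1(2) and Poincaré duality. Mayer–Vietoris for $M$ now shows that $H_2(W)\to H_2(M)$ is injective.

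So there is a closed 2-form $\zeta$ on $M$ with nonzero integral over each $T_{\gamma_v}$. Adding an exact form, we arrange that $\zeta=\eta_v\wedge d\arg w$ on $P_v\times\{r_2\le|w|\le r_1\}$, where $\eta_v$ is closed and equals $c_v\,dx$ on the annulus. Reversing $x$ if necessary, we have $c_v>0$. Choose $\epsilon>0$ so that $\omega_\epsilon=\omega+\epsilon\zeta$ exceeds $\omega/2$ on $J$-complex lines and $K\cdot[\omega_\epsilon]\le A+1$.

*The twist.* Let $N$ be a positive integer. Define diffeomorphisms of $P_v$, supported in the annulus, by
$$\phi_r(x,y)=(x+N\tau(r)\varrho(y),\,y).$$
Here $\tau$ is nondecreasing and rises from $0$ to $1$ inside $(r_2,r_1)$. The function $\varrho\ge0$ has compact support in $(-2,2)$ and equals $1$ on $[-1,1]$. The *leaves*
$$L_p=\{(\phi_{|w|}(p),w)\},\qquad p\in P_v,$$
foliate the product region. Let $\pi$ be the projection $L_p\mapsto p$.

The product form $\kappa$ is positive on the leaves, and $\zeta$ is nonnegative on them. So the leaves are $\omega_\epsilon$-symplectic. For $p\in B_i$, the part of $L_p$ in $\{r_2\le|w|\le r_1\}$ has $\omega_\epsilon$-area at least $2\pi\epsilon c_vN$.

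The tame complex structures preserving a given symplectic plane form a contractible set. We can therefore change $J$ in the interior of $P_v\times\{r_2\le|w|\le r_1\}$, keeping it $\omega_\epsilon$-tame, so that all leaves are $J$-holomorphic. Finally, perturb $J$ slightly and generically outside the neck $\mathcal N=\overline{U_{t_0+1}\setminus U_{-\ell}}$. Outside the twisted regions, $\omega$ still tames $J$.

Let $\Sigma$ be a $J$-cycle in the class $K$. Its $\omega_\epsilon$-area is at most $A+1$, so its $\kappa$-area outside the twisted regions is at most $2A+2$. Take $r$ as in the choice of the lower end, and set
$$R_v=P_v\times\{r\le|w|\le r_0\}.$$
The parts of $\Sigma$ on the two ends of $R_v$ project under $\pi$ into a union $\mathcal D$ of disjoint disks whose total diameter is $O(d_0)$. After shrinking $P_v$ slightly, we may assume that these disks miss $\partial P_v$.

**Lemma 3.3.** *If $N$ is large, then every connected component $\Sigma_1$ of the normalization of $\Sigma\cap R_v$ has positive degree over $P_v\setminus\mathcal D$.*

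*Proof.* The map $\pi|_{\Sigma_1}$ is proper over the connected surface $P_v\setminus\mathcal D$. If its image meets that surface, then $\Sigma_1$ is not a leaf, and the degree is positive by positivity of intersections with the leaves.

Otherwise $\Sigma_1$ lies over one disk of $\mathcal D$. It is not closed, since it would then have degree zero and lie in a leaf. Its projection to the annulus $\{r\le|w|\le r_0\}$ has a constant degree $d$. This projection is holomorphic near both ends, so $d\ge1$ and $\Sigma_1$ reaches both ends. At the upper end $\Sigma$ is close to $C$. Hence $\Sigma_1$ lies in a tube $\pi^{-1}(B_i)$.

Identify the tube with the product of $B_i$ and the annulus, using $\pi$ and $w$. Let $\mu$ be the pullback to the tube of the restriction of $\omega_\epsilon$ to the central leaf. The radial homotopy in $B_i$ gives $\omega_\epsilon-\mu=d\lambda$. Let $f_1(|w|)\ge0$ be a cutoff function equal to $1$ on $[r_2,r_1]$ and supported in $(r_2/2,2r_1)$. Then
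$$\int_{\Sigma_1}\big(f_1\mu+d(f_1\lambda)\big)=d\int_{\text{leaf}}f_1\mu\ \ge\ 2\pi\epsilon c_vN .$$

The integrand equals $\omega_\epsilon$ for $r_2\le|w|\le r_1$. Elsewhere it is independent of $N$, because $\phi_{r_1}$ is the identity on $B_i$, and there $J=I$. So on $J$-complex lines it is at most a constant times $\omega_\epsilon$, with the constant independent of $N$. For large $N$ this contradicts the area bound $A+1$. ∎

Fix such an $N$. A proper map of nonzero degree to a surface of genus $g_v$ pulls back a $2g_v$-dimensional symplectic subspace of compactly supported first cohomology. So each $\Sigma_1$ has genus at least $g_v$. In particular, spheres in $\Sigma$ and disks in $\Sigma\cap W^+$ miss every $R_v$. They are therefore $\omega$-symplectic wherever they are immersed.

### 3.3. Proof of Proposition 3.1

No closed $J$-curve lies in $\mathcal N$. Such a curve has intersection number zero with the leaves, whose boundary circles are torsion in $Y$. It would thus miss the twisted regions and be an $I$-holomorphic curve in $U\setminus E$, which is impossible.

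Write $\Sigma=\sum m_j\Sigma_j$ with distinct irreducible $\Sigma_j$. Each $\Sigma_j$ meets the region where $J$ is generic, so it has nonnegative index. With the adjunction formula, this gives
$$K\cdot\Sigma_j\le\Sigma_j^2,\tag{3.2}$$
and equality forces $\Sigma_j$ to be embedded.

If $\Sigma_j^2<0$, then (3.2) and adjunction make $\Sigma_j$ an embedded $(-1)$ sphere. As $W^+$ is minimal, the components contained in $W^+$ have $\Sigma_j^2\ge0$. The other components have $m_j=1$. In both cases,
$$K\cdot\Sigma_j=m_j\Sigma_j^2+\sum_{i\ne j}m_i\,\Sigma_i\cdot\Sigma_j\ \ge\ \Sigma_j^2 .$$
So equality holds throughout, and the $\Sigma_j$ are embedded and pairwise disjoint.

Let $\Sigma^{\rm out}$ be the union of the components that leave $W^+$. Then $K\cdot\Sigma^{\rm out}=(\Sigma^{\rm out})^2\le K^2$. Near $\partial W^+$, this surface is a graph $C^1$-close to $C$. Cut off the graph so that it agrees with $C$ there, and let $F$ be the resulting surface in $W^+$.

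The closed symplectic surface $F\cup(C\setminus U_{t_0})$ is homologous to $\Sigma^{\rm out}$, since the part of $\Sigma^{\rm out}$ outside $W^+$ has degree one in a tubular neighborhood of $C$. By adjunction its Euler characteristic is $-2(\Sigma^{\rm out})^2\ge-2K^2$. Also $\chi(C)=-2K_S^2$ and $K^2-K_S^2=\delta(W)$. Subtracting gives $\chi(F)-n\ge-2\delta(W)$, which is (1).

A component of $F$ with boundary on a curvette of an essential vertex $v$ meets $R_v$. The regions $R_v$ are disjoint, so the genera given by Lemma 3.3 add up. This proves (2).

For (3), we have seen that $\Delta$ is symplectic. Let $e$ be the Euler number of its normal bundle, relative to the boundary framing that extends over $D$. Choose a chain in $Y$ bounded by $m\,\partial D$ for some $m>0$. Use it to close up $m\Delta$ and $mD$ to cycles $\hat\Delta$ in $W^+$ and $\hat D$ in $U$.

Splitting the tangent bundle along each disk gives $K\cdot\hat\Delta-K_S\cdot\hat D=-me$. We can also compute both terms as intersection numbers with $\Sigma$ and $C$. The disks are disjoint from the rest of these curves, and the contributions near the boundary agree, so the same difference equals $me$. Hence $e=0$. ∎

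## 4. Disks yield surgeries

**Proposition 4.1.** *In Proposition 3.1, take $t_0$ sufficiently negative. If $F$ has a disk component with boundary on a curvette $D$ of $E_v$, then $W$ is a surgery along the union $E'$ of the other components of $E$.*

We first describe the complement of $D$ in the resolution. Take $\psi'$ as in (2.1), with $D_v=D$, and perturb it so that its restriction to $E_v$ is Morse. Let $h:(-\infty,t_0)\to\mathbb R$ be convex, equal to $t/\nu_v$ for $t\ll0$, and tending to $+\infty$ at $t_0$. For a constant $\Lambda>0$, set
$$\rho=e^{\psi'}+\Lambda e^{h(\psi)}\quad\text{on }\operatorname{Int}U_{t_0}\setminus(D\cup E').$$

**Lemma 4.2.** *For $t_0$ sufficiently negative and $\Lambda$ large, $\log\rho$ is smooth, proper and strictly plurisubharmonic. It has finitely many critical points, all nondegenerate and of index $0$ or $1$. Its low level sets are isotopic to $\partial U'$ through strictly pseudoconvex hypersurfaces.*

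*Proof.* Near $E_v\setminus E'$, the function $e^{h(\psi)}$ is $|s_v|^2$ times a smooth positive function. Smoothness and properness follow. The Levi form of $\log\rho$ is at least $(e^{\psi'}/\rho)\,dd^c\psi'$, so it is positive.

Call a point of $E$ *regular* if near it there is a vector field, tangent to $E$ and $D$, that increases both $\psi$ and $\psi'$. Near such a point $\rho$ has no critical points, whatever $h$ and $\Lambda$ are. Write $X_z$ for the radial field of a coordinate $z$, and use coordinates with $E_v=\{w=0\}$.

* At a point of $E'$, use the sum of the radial fields normal to the components of $E$ through it.
* At $D\cap E_v$, with $D=\{z=0\}$, use $X_w-X_z$.
* At a non-critical point of $\psi'|_{E_v}$, add a large multiple of $X_w$ to a field along $E_v$ that increases $\psi'$.

So all points are regular except the critical points of $\psi'|_{E_v}$. These are finite in number, and they have index $0$ or $1$ because $\psi'|_{E_v}$ is strictly subharmonic. Choose $t_0$ so that $U_{t_0}$ is covered by the neighborhoods of regular points together with small charts around these critical points.

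In such a chart, $X_w\rho=0$ implies $\Lambda|w|^2=O(|w|)$. So critical points of $\rho$ have $w=O(1/\Lambda)$. Put $u=\sqrt\Lambda\,w$. As $\Lambda\to\infty$, the function $\rho$ converges in $C^2$, on sets where $u$ is bounded, to $e^{\psi'(z,0)}$ plus a positive function of $z$ times $|u|^2$. For large $\Lambda$ the chart therefore contains exactly one critical point. It is nondegenerate and has the same index as that of $\psi'|_{E_v}$.

Finally, the functions $e^{\psi'}+s\Lambda e^{h(\psi)}$, $0\le s\le1$, have no critical points near $E'$. This gives the isotopy. ∎

We also need Eliashberg's splitting theorem [E1]; see [CM, §1]. If a contact manifold $Z$ is obtained from $Z'$ by attaching Weinstein 1-handles, then every minimal filling of $Z$ is equivalent to one obtained by attaching these handles to a filling of $Z'$. Moreover, a connected minimal filling having the standard $S^3$ as a boundary component is equivalent to the standard ball [E1, E2, M2].

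*Proof of Proposition 4.1.* Let $\Delta$ be the disk. Let $O_0\subset U_{t_0}$ be a thin neighborhood of $D\cup\partial U_{t_0}$, and let $O\subset W^+$ be a thin neighborhood of $\Delta\cup\partial W^+$. By Proposition 3.1(3), the identity near the boundary extends to a diffeomorphism $O_0\to O$ that takes $D$ to $\Delta$ and matches their oriented symplectic normal bundles.

The pushforward of $I$ is tame along $\Delta$, and hence on $O$ after shrinking. Extend it to a tame almost complex structure on $W^+$.

For large $c$, the set $\{\rho\ge c\}\cup D$ lies in $O_0$. Move the outer boundary slightly inward, keeping $Z=\{\rho=c\}$ in the interior, and call the resulting compact piece $B$. We have
$$\log\rho=\psi'+\log\big(1+\Lambda e^{h(\psi)-\psi'}\big),$$
and the last term is smooth across $D$. So $dd^c\log\rho$ extends to a Kähler form on $B$. Its class on $Y$ is a multiple of the dual of the torsion knot $\partial D$. Thus $B$ is a Kähler cobordism.

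Next, $\omega|_Z$ is exact. The group $H_2(O_0;\mathbb R)$ is spanned by $H_2(Y;\mathbb R)$ and the class $\hat D$ of Section 3.3. Classes from $Y$ have intersection number zero with $D$. The class $\hat D$ does not, since $U$ is negative definite. As $Z$ misses $D$, the image of $H_2(Z;\mathbb R)$ lies in that of $H_2(Y;\mathbb R)$, on which $\omega$ vanishes.

Lemma 2.2 now gives $W\simeq V\cup B$, where $V$ is a minimal filling of $Z$. By Lemma 4.2, the region $B_1$ between $\partial U'$ and $Z$ is a Stein cobordism built from 0-handles and 1-handles. The splitting theorem gives $V\simeq W'\cup B_1$ for a filling $W'$ of $\partial U'$. Therefore
$$W\simeq(W'\cup B_1)\cup B\simeq W'\cup(U\setminus U').\qquad∎$$

## 5. Topology of fillings and proofs of the main theorems

### 5.1. The structure theorem

For a filling $W'$ and a vertex $v$ of the corresponding curve, set
$$d_v=\begin{cases}k_v+g_v-1&\text{if }v\text{ is essential for }W',\\ k_v/2&\text{otherwise.}\end{cases}$$
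Since $d_v\ge k_v/2$, the next theorem contains Theorem 1.4.

**Theorem 5.1.** *Every minimal filling $W$ is a surgery $W'\cup(U\setminus U')$ along a curve $E'\subset E$ with the following property. For each connected component $W'_j$ of $W'$, the surface $F\subset W'_j$ of Proposition 3.1 has no disk components, and*
$$\sum_v d_v\le\delta(W_j'),$$
*where the sum is over the vertices whose curves are replaced by $W_j'$.*

*Proof.* The filling $W$ is trivially a surgery along $E$. Choose $E'$ with the fewest components such that $W$ is a surgery along $E'$. By Proposition 4.1, the surface $F\subset W'_j$ has no disk components.

Let its components have genera $\gamma_i$ and $n_i$ boundary circles. Then $n=\sum n_i=\sum k_v$, and Proposition 3.1(1) reads
$$\delta(W'_j)\ge n+\sum_i(\gamma_i-1).$$
A component with boundary at essential vertices $v_1,\dots,v_l$ has $\gamma_i-1\ge\sum_s(g_{v_s}-1)$, by Proposition 3.1(2). Every essential vertex occurs for some component, since its $k_v$ is positive. Any other component has boundary only at inessential vertices, and it has $\gamma_i-1\ge-n_i/2$ because it is not a disk. Adding these inequalities gives the result. ∎

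To apply this, we compute $\delta$. Let $W$ be connected with connected boundary $Y$, let $r$ be the number of components of $E$, and let $b_2^0$ denote the nullity of the intersection form. The exact sequence of $(W,Y)$ gives $b_1(Y)=b_1(W)-b_3(W)+b_2^0(W)$. Also $\chi(U)=1-b_1(Y)+r$ and $\sigma(U)=-r$. Hence
$$\delta(W)=r-b_2^-(W)+4b_2^0(W)+5b_2^+(W)-4b_3(W).\tag{5.1}$$

### 5.2. Uniqueness of fillings

**Lemma 5.2.** *Suppose that the singularity is rational, or that its graph is a tree with $b_v>a(v)+2g_v$ for all $v$. Then a connected filling having $Y$ as a boundary component has connected boundary and $b_2^+=0$.*

*Proof.* Ozsváth and Szabó show that a filling with $b_2^+>0$ or with disconnected boundary gives a non-torsion element of the reduced Heegaard Floer homology of $-Y$ [OS1, Theorem 4.2]. The element lies in the Spin$^c$ structure of $\xi$, and the coefficients are twisted by $[\omega|_Y]$. In our case this Spin$^c$ structure is torsion and $[\omega|_Y]=0$. So it suffices to show that $HF_{\rm red}(Y,\mathfrak s;\mathbb Q)=0$ for torsion $\mathfrak s$. For rational singularities, $Y$ is an L-space [Né].

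In the other case, put $n_v=b_v-a(v)$ and $g=\sum g_v$. We claim that every forest $\Gamma$ with all $n_v>2g_v$ satisfies
$$\dim\widehat{HF}(Y_\Gamma;\mathbb Q)\le2^{2g}\,|\det\Gamma|.$$
For one vertex, $Y_\Gamma$ is a large surgery on the Borromean knot of genus $g$, whose knot Floer homology has rank $2^{2g}$. The claim then follows from the large surgery formula [OS2]. The Künneth formula handles forests without edges.

Given an edge, let $\Gamma_1$ be obtained by deleting it, keeping all $n_v$. Let $\Gamma_2$ be obtained by contracting it, adding the genera and the numbers $n_v$ of its ends. Both satisfy the hypothesis. Blow up the edge with a vertex of weight $+1$. Surgeries with coefficients $\infty$, $0$ and $+1$ on the new vertex give $Y_{\Gamma_1}$, $Y_{\Gamma_2}$ and $Y_\Gamma$.

Minus the intersection matrix is the Laplacian of $\Gamma$ plus $\operatorname{diag}(n_v)$, so $|\det\Gamma|=|\det\Gamma_1|+|\det\Gamma_2|$. The surgery exact triangle proves the claim by induction on the number of edges.

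The triple cup product on $H^1(Y;\mathbb Q)$ vanishes, because these classes extend over $U$. So $HF^\infty(Y,\mathfrak s;\mathbb Q)$ has rank $2^{2g}$ for each of the $|\det\Gamma|$ torsion Spin$^c$ structures, by [KM, §35] and [KLT]. These towers already account for the whole bound on $\dim\widehat{HF}$. Hence the reduced homology vanishes. ∎

*Proof of Theorem 1.1.* Let $W$ be a minimal filling, and take $E'$ and $W'$ from Theorem 5.1. Suppose that $E'\ne\emptyset$. The hypotheses pass to connected subgraphs. So by Lemma 5.2, a component $W'_j$ has connected boundary and $b_2^+=0$. Let $r'$ be the number of curves it replaces.

For a tree, the real second homology of the link is spanned by the tori $T_\gamma$. Its image is the null space of the intersection form of $W'_j$, so $b_2^0(W'_j)\le2\sum_{v\text{ essential}}g_v$. Theorem 5.1 and (5.1) give
$$\sum d_v\le r'+8\sum_{v\text{ essential}}g_v,$$
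that is,
$$\sum_{v\text{ essential}}(b_v-5g_v-4)+\frac12\sum_{v\text{ inessential}}(b_v+2g_v-4)\le0 .$$
Every term is positive, a contradiction. So $E'=\emptyset$ and $W\simeq U$.

Every filling is a blow-up of a minimal one. The minimal resolution of $(X,0)$ is itself a minimal filling, so it is equivalent to our model $U$. ∎

*Proof of Theorem 1.2.* As before, each $W'_j$ has connected boundary and $b_2^+=0$. Now $b_2^0=0$ and $b_1=b_3$, so
$$\tfrac12\sum(b_v-2)\le\delta(W'_j)=r'-b_2(W'_j)-4b_1(W'_j).$$
Since $b_v\ge4$, all $b_v$ equal $4$, the filling $W_j'$ is a rational homology ball, and $n=2\delta(W'_j)$. Thus $\chi(F)\ge0$. As $F$ has no disk components, it is a union of annuli.

Disjoint surfaces in a rational homology ball have boundaries with linking number zero. But the boundaries of disjoint curvettes have positive linking number, since all entries of minus the inverse of the intersection matrix are positive. So $F$ is a single annulus, $n=2$, and $r'=1$.

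Therefore $E'$ is a set of disjoint $(-4)$ curves, each replaced by a rational homology ball filling of $L(4,1)$. This filling is unique up to deformation [M1, PV]. So is its gluing, because the contact mapping class group of $L(4,1)$ is trivial [Mi]. Hence $W$ is the rational blowdown along $E'$.

Finally, contract the corresponding curves in the minimal resolution of $(X,0)$. The $\mathbb Q$-Gorenstein smoothings of the resulting quotient singularities extend to this partial resolution, and the family blows down to a smoothing of $(X,0)$ [W1, KSB]. Its Milnor fiber is diffeomorphic to the rational blowdown. ∎

### 5.3. Non-smoothable singularities

*Proof of Theorem 1.3.* Let $g=\sum g_v$, and let $c$ be the first Betti number of the graph, so that $b_1(Y)=2g+c$. In the resolution of $(X,0)$, for $j\ge1$, the bundle $\mathcal O_E(-jE)$ has degree
$$j(b_v-a(v))>2g_v-2+a(v)=\deg\omega_E|_{E_v}$$
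on each $E_v$. By Serre duality it has no $H^1$. So the geometric genus is $p_g=h^1(\mathcal O_E)=g+c$.

Let $W$ be the Milnor fiber of a smoothing. It is Stein, so it is minimal and has $b_3(W)=0$. Also $b_1(W)=0$ by [GS], and $b_2^0(W)+b_2^+(W)=2p_g$ by [St]. Hence $b_2^0(W)=2g+c$ and $b_2^+(W)=c$.

Take $E'$ and $W'$ from Theorem 5.1, and let $r'$ be the number of components of $E'$. The classes of $U$ orthogonal to $E'$ are carried by $U\setminus U'$, so $b_2^-(W)\ge r-r'$. By (5.1),
$$\delta(W)\le r'+8g+9c.$$

Every class in $H_1(U;\mathbb R)$ comes from $Y$. Its image in $H_1(U,U';\mathbb R)\cong H_1(W,W';\mathbb R)$ vanishes, because $b_1(W)=0$. So $H_1(E';\mathbb R)\to H_1(E;\mathbb R)$ is onto. Thus $E'$ contains all the curves of positive genus and all the cycles, and $c\le\frac12\sum_{E_v\subset E'}a(v)$.

The vanishing of $b_1(W)$ also makes $H_2(Y;\mathbb R)\to H_2(W;\mathbb R)$ injective. So every vertex of positive genus is essential for $W'$. Summing the inequalities of Theorem 5.1 gives
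$$\sum_{E_v\subset E'}\Big(d_v-1-8g_v-\tfrac92a(v)\Big)\le0 .$$
The summand is $b_v-5g_v-4-\frac92a(v)$ if $g_v>0$, and $\frac12(b_v-4-9a(v))$ if $g_v=0$. Both are positive, so $E'=\emptyset$. Then $g=c=0$ and $p_g=0$, so $(X,0)$ is rational. ∎

## 6. Further comments and questions

For $g\ge2$ we have not found the optimal constant in Theorem 1.1. For a single curve, Hartshorne's theorem on curves of high self-intersection [Ha] rests on the adjoint linear system, and the threshold is $4g+5$. The twisting in Section 3.2 is a partial substitute for the adjoint system. It gives $F$ genus at least $g$, whereas in the hyperelliptic example of the introduction $F$ has genus $2g-1$.

**Question 6.1.** Does Theorem 1.1 hold when $b_v\ge4g_v+5$ for all $v$, apart from the cone of degree $9$ over an elliptic curve?

Theorem 5.1 applies to graphs with cycles. By (5.1), it shows that if all $b_v$ are large, any minimal filling other than the resolution has large $b_2^+$. The examples of [KO] show that strong fillings other than the resolution always exist for cusps.

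**Question 6.2.** For a fixed graph with cycles and fixed genera, is the Stein filling unique once all $b_v$ are sufficiently large?

The unexpected fillings of [PS1] all come from graphs containing $(-2)$ curves. By Theorem 1.2, a rational singularity with an unexpected filling has a $(-2)$ curve or a $(-3)$ curve.

**Question 6.3.** Can a rational singularity without $(-2)$ curves have an unexpected filling?
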